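\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{Prescribing the Euler classes of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston conjectured that every even class of dual Thurston norm one on a closed hyperbolic 3-manifold is the Euler class of a taut foliation. Gabai proved this for vertices of the dual unit ball, and Yazdi found counterexamples in general. For every shape of the dual unit ball and every $N$, we construct closed hyperbolic 3-manifolds on which a class of norm one is realized exactly when it is divisible by $2N$. The number of realized classes can be polylogarithmic in the number that the conjecture predicts. For first Betti number two we classify, up to scale, all possible sets of Euler classes of norm one: symmetry and Gabai's theorem are the only constraints.
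\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented hyperbolic 3-manifold with first Betti number $b$. Foliations and contact structures are always co-oriented. We use coordinates $H^2(M;\R)=\R^b$ in which the integral lattice is $\Z^b$, and call a class \emph{even} if it lies in $2\Z^b$. Write $B^*(M)$ for the unit ball of the dual Thurston norm, $\E(M)$ for the set of real Euler classes of taut foliations, and
\[ \E_1(M)=\E(M)\cap\partial B^*(M). \]
The set $\E(M)$ is symmetric about the origin and consists of even classes. Thurston proved that $\E(M)\subset B^*(M)$. His \emph{Euler class one conjecture} asserts that $\E_1(M)$ contains every even class of norm one \cite{Thurston}. The conjecture holds for vertices; see \cite[Theorem 1.4]{GY}.

\begin{thm}[Gabai]\label{vertices}
Every vertex of $B^*(M)$ belongs to $\E(M)$.
\end{thm}

Yazdi \cite{Yazdi}, using his fully marked surface theorem with Gabai \cite{GY}, disproved the conjecture. His manifolds have $b=2$, their dual unit ball is a rectangle, and the midpoints of two opposite sides are not realized. Sivek and Yazdi showed that these midpoints are Euler classes of fillable contact structures \cite{SY}. Liu proved that every closed hyperbolic 3-manifold has a finite cover with an even class of norm one that is not realized by any weakly fillable contact structure, and hence not by any taut foliation \cite{Liu}. For related work see Cigna \cite{Cigna} on the Whitehead link exterior and Xie \cite{Xie} on graph manifolds. The survey \cite{Survey} notes that there is not even a conjectural description of the realized classes.

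The counterexamples of Yazdi and Liu single out particular missing classes. Here we determine the whole set $\E_1(M)$ for a family of manifolds, and find that the conjecture can fail almost everywhere, whatever the shape of the ball.

\begin{maintheorem}
Let $b\geq2$, and let $P=-P$ be a rational polytope in $\R^b$ with non-empty interior. There are positive integers $q_0$ and $C$ with the following property. For every $N\geq1$ and every multiple $q\geq C\log(2N)$ of $q_0$, there are infinitely many closed hyperbolic 3-manifolds $M$ with $b_1(M)=b$,
\[ B^*(M)=2NqP \qquad\text{and}\qquad \E_1(M)=\partial B^*(M)\cap 2N\Z^b. \]
\end{maintheorem}

For $N=1$ the conjecture holds for the real classes of these manifolds. For $N>1$ it fails on every proper face of positive dimension. With $q$ as small as allowed, $\E_1(M)$ has $O((\log 2N)^{b-1})$ elements, whereas there are at least $N^{b-1}$ even classes of norm one.

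Moreover, all but finitely many rational points of $\partial P$ give counterexamples. Indeed, take finitely many rational points $a\in\partial P$ with $q_0a\notin\Z^b$. Let $N$ be a common denominator for them, and let $q/q_0$ be a large prime. Then the classes $2Nqa$ are even and none is realized.

In the setting of Yazdi's theorem we obtain a complete answer up to scale.

\begin{thm}\label{rank2}
For a finite set $E\subset\Q^2$ the following are equivalent.
\begin{enumerate}
\item There are a closed hyperbolic 3-manifold $M$ with $b_1(M)=2$ and a number $n>0$ such that $\E_1(M)=nE$.
\item $E=-E$, $E$ spans $\R^2$, and $E$ lies on the boundary of its convex hull.
\end{enumerate}
When they hold, $n$ can be taken arbitrarily large.
\end{thm}

In particular, the dual unit ball can be an arbitrarily large polygon of any rational symmetric shape on whose boundary only the vertices are realized. For $b\geq3$ we do not prove the analogue of Theorem \ref{rank2}. We do prove it for one face at a time, with no scaling, and we show that Theorem \ref{vertices} can account for all non-zero Euler classes of a counterexample.

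\begin{thm}\label{face}
Let $b\geq2$ and let $A\subset 2\Z^{b-1}\times\{0\}$ be any non-empty finite set. There are infinitely many closed hyperbolic 3-manifolds $M$ with $b_1(M)=b$ such that, for some face $F$ of $B^*(M)$, the pair $(F,F\cap\E(M))$ is a translate of $(\operatorname{conv}A,A)$.
\end{thm}

\begin{thm}\label{only}
For every $b\geq3$ there are infinitely many closed hyperbolic 3-manifolds $M$ with $b_1(M)=b$ that violate the conjecture, and for which $\E(M)\setminus\{0\}$ is the set of vertices of $B^*(M)$.
\end{thm}

The proofs show that all four results remain true with tight contact structures of either sign in place of taut foliations.

\subsection{The key new idea}
We build a hyperbolic manifold $M$ over a 2-complex $K$, with a pair of pants over each edge. The boundary curves of the pants are parallel to the components of a rationally null-homologous link. Given a tight contact structure, make this link Legendrian with maximal twisting. The relative Euler numbers of the pants then form an integral flow on the 1-skeleton of $K$, of size at most one on each edge. Conversely, every flow with values $\pm1$ comes from a taut foliation. So Euler classes are images of lattice points of a high-dimensional flow polytope, and such an image need not contain all the lattice points of its convex hull. The fully marked surface theorem is not used.

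Several ingredients have earlier sources. The construction is a variant of Turaev's shadows \cite{TuraevBook}, in the form used by Costantino and D.~Thurston \cite{CT}, and the resulting norm is essentially Turaev's norm on 2-complexes \cite{Turaev}. Eulerian coorientations describe the lattice points of dual unit balls of intersection norms by Cossarini and Dehornoy \cite{CD}, and Sane related those norms to Thurston norms \cite{Sane}. Maximizing the twisting of fibers is the standard first step in the contact topology of Seifert manifolds, as in \cite{Honda2}. Matching holonomies by infinite concatenation goes back to Gabai \cite{Gabai92}.

\subsection{Plan of the proof}
Section \ref{s:prelim} collects the tools. Sections \ref{s:construction}--\ref{s:euler} construct $M$ from $K$ and describe its Euler classes (Theorem \ref{dictionary}). The rest of the paper is combinatorial. The Main Theorem is proved in Section \ref{s:main}, and Theorems \ref{rank2}--\ref{only} in Section \ref{s:prescribe}.

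\section{Preliminaries}\label{s:prelim}

\subsection{Foliations}
Every topological foliation is isotopic to one of class $C^{\infty,0}$ \cite{Calegari}, and we allow this regularity. In a closed oriented 3-manifold, a leaf that meets no closed transversal is a torus \cite{Goodman}. Leaves of taut foliations are $\pi_1$-injective \cite{Novikov}. For sutured manifolds we follow \cite[Section 2]{Yazdi}.

\begin{thm}[Gabai {\cite[Theorems 4.2 and 5.1]{Gabai83}}]\label{sutured}
Let $(B,\gamma)$ be a connected irreducible sutured manifold with $H_2(B,\gamma)\neq0$. Suppose that $R(\gamma)$ is incompressible and norm-minimizing in $H_2(B,\gamma)$. Then $(B,\gamma)$ has a taut foliation that is tangent to $R(\gamma)$ and induces a suspension foliation on each annulus of $\gamma$.
\end{thm}

A solid torus with $2k\geq2$ longitudinal sutures is foliated by a \emph{stack of saddles}; see \cite[Section 3]{Yazdi}. Its compact leaves are the $2k$ tangential boundary annuli. The holonomy of each suture is a \emph{shift}, that is, a homeomorphism of $I=[0,1]$ fixing only the endpoints. For $k=1$ this is the suspension of a shift over an annulus.

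\subsection{Contact structures}
A taut foliation of a closed hyperbolic 3-manifold can be $C^0$-approximated by tight contact structures \cite{ET,Bowden,KR}. These have the same Euler class as the foliation. We use the following facts about convex surfaces, due to Giroux, Kanda and Honda \cite{Giroux,Kanda,Honda}. For (3), see \cite[Proposition 3.18 and Lemma 4.4]{Honda}.

\begin{thm}\label{convex}
Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$ in a tight contact manifold. Suppose that its boundary components are Legendrian, with twisting numbers $-t_j\leq0$ relative to $\Sigma$. After a perturbation fixing the boundary, $\Sigma$ is convex. Its dividing set then has $\sum t_j$ arcs and splits $\Sigma$ into $\Sigma_+$ and $\Sigma_-$, and the following hold.
\begin{enumerate}
\item No closed dividing curve bounds a disk in $\Sigma$.
\item The Euler number of the contact structure on $\Sigma$, relative to the tangent field of $\partial\Sigma$, is $\chi(\Sigma_+)-\chi(\Sigma_-)$.
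\item If a dividing arc cuts off a half-disk along the $j$-th boundary component, then that component is smoothly isotopic, within a neighborhood of $\Sigma$, to a Legendrian curve with twisting number $-t_j+1$.
\end{enumerate}
\end{thm}

\subsection{Graph exteriors without small surfaces}

\begin{lem}\label{block}
Every finite trivalent graph $G$, possibly disconnected, embeds in an integral homology sphere so that its exterior $B$ has the following properties. It is irreducible, its boundary is incompressible, and every connected, orientable, properly embedded incompressible surface $S\subset B$ with $\chi(S)\geq\chi(\partial B)$ is boundary parallel.
\end{lem}

\begin{proof}
Embed $G$ in $S^3$. Take a stabilized Heegaard splitting $W\cup H$ of its exterior, of genus at least three, where $H$ is a handlebody and $\partial_-W=\partial N(G)$. Then $W\cup N(G)$ and $H$ form a Heegaard splitting of $S^3$. Regluing by a suitable element of the Torelli group gives a homology sphere with a splitting of arbitrarily large Hempel distance \cite{LMW}. Compressing disks of $W$ are compressing disks of $W\cup N(G)$, so the splitting of the new exterior has at least this distance. Finally, a connected essential surface $S$, possibly a sphere or a disk, bounds the distance of any splitting of a compact orientable 3-manifold by $2-\chi(S)$ \cite[Theorem 3.1]{Scharlemann}.
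\end{proof}

\section{Construction of the 3-manifolds}\label{s:construction}

Let $K$ be a finite connected 2-complex whose 1-skeleton $\Gamma$ has at least one edge. We assume that the 2-cells are attached along closed edge paths of positive length, which may backtrack. Orient the edges. The \emph{valence} $d_e$ of an edge $e$ is the total number of times that the attaching paths cross it. Let $h\colon Z_1(\Gamma;\R)\to H_1(K;\R)$ be the natural map, and put
\[ Q=\{f\in Z_1(\Gamma;\R): |f_e|\leq d_e-2\text{ for every edge }e\}. \]

\begin{thm}\label{dictionary}
Suppose that $d_e\geq3$ for all $e$. There are infinitely many closed hyperbolic 3-manifolds $M$, each with an identification of $H^2(M;\Z)$ and $H_1(K;\Z)$ modulo torsion, such that:
\begin{enumerate}
\item If $f\in Q$ is integral and $f_e\equiv d_e \pmod 2$ for all $e$, then $h(f)\in\E(M)$.
\item The real Euler class of any taut foliation or tight contact structure on $M$ equals $h(f)$ for some integral $f\in Q$ that vanishes in $H_1(K;\Z/2)$.
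\item $B^*(M)=h(Q)$.
\end{enumerate}
\end{thm}

\textbf{Step I}: \textit{Normalizing the complex.}
Replace each edge $e$ with $d_e>3$ by $d_e-2$ parallel edges, and join consecutive ones by bigons. Distribute the old crossings of $e$ among them, two to each outer edge and one to each inner edge. Now all valences equal three.

Next, for each 2-cell $\rho$, add loops $x_1,x_2,x_3$ at a vertex of $\partial\rho$. Insert $x_1x_2^{-1}$ into $\partial\rho$, and add cells along $x_1x_2^{-1}$, $x_2x_3^{-1}$ and $x_3^2x_1^{-1}$. The new loops have valence three, and with the three new cells they form an acyclic subcomplex.

Collapsing back to the original complex is an isomorphism on homology with any coefficients, and it maps the new $Q$ onto the old one. A cycle as in (1) lifts to a cycle with values $\pm1$ that equals $1$ on all the new loops. Regard the lift as an orientation of $\Gamma$. Then every attaching path crosses some edge forwards and some edge backwards. We call a $\pm1$-valued cycle with this property \emph{mixed}. From now on we may assume that all valences are three, and it is enough to prove (1) for mixed cycles.

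\medskip
\textbf{Step II}: \textit{The manifold $X$.}
The link of a vertex $v$ of $K$ is a trivalent graph $G_v$. Let the \emph{block} $B_v$ be its exterior as in Lemma \ref{block}. The meridians of the edges of $G_v$ generate $H_1(B_v)$. They split $\partial B_v$ into one pair of pants for each edge-end at $v$ and one annulus for each corner of a 2-cell at $v$.

For each edge $e$, take a pair of pants $\Sigma_e$ whose boundary circles are labelled by the three crossings of $e$. Glue the ends of $\Sigma_e\times I$ to the two corresponding pants in the blocks, respecting labels and orientations. The result is a compact oriented 3-manifold $X$ with one boundary torus $T_\rho$ for each 2-cell $\rho$. This torus is a cyclic union of annuli, coming alternately from the products $\Sigma_e\times I$ and from the blocks. Let $\mu_\rho$ be the common slope of their cores, and choose $\lambda_\rho$ with $\mu_\rho\cdot\lambda_\rho=1$ in the boundary orientation. We identify $\Sigma_e$ with $\Sigma_e\times\{0\}$ and co-orient it by $e$.

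\medskip
\textbf{Step III}: \textit{The closed manifold.}
Let $n$ be a large integer. Fill each $T_\rho$ by a solid torus $V_\rho$ with meridian $\lambda_\rho+n\mu_\rho$, and call the result $M$. Note that $\mu_\rho$ is a longitude of $V_\rho$. There is a map $\pi\colon M\to K$ sending $B_v$ to $v$, $\Sigma_e\times I$ to $e$, and $V_\rho$ to $\rho$.

\section{Properties of the constructed manifolds}

\begin{lem}
For large $n$ the manifold $M$ is hyperbolic, and infinitely many distinct manifolds arise.
\end{lem}

\begin{proof}
The blocks are irreducible and the pants are incompressible in them. Hence $X$ is irreducible and the blocks are $\pi_1$-injective. In particular $\pi_1(X)$ contains a closed surface group of genus at least two, so $X$ is not Seifert fibered.

Let $T\subset X$ be an incompressible torus meeting the pants minimally. By Lemma \ref{block}, it does not lie in a block. Thus it is a union of annuli, each boundary parallel in a block, whose boundary curves are peripheral in the pants. By minimality, each annulus is parallel to one of the annuli of $\partial X\cap\partial B_v$, extended by collars in the pants. These parallelisms fit together and show that $T$ is peripheral.

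By Thurston's hyperbolization and Dehn filling theorems \cite{ThurstonBull}, $X$ is hyperbolic, and so is $M$ for large $n$. The cores of the $V_\rho$ are geodesics whose lengths tend to zero, which gives the last claim.
\end{proof}

\begin{lem}
For large $n$, the map $\pi_*\colon H_1(M;\Z)\to H_1(K;\Z)$ is an isomorphism modulo torsion.
\end{lem}

\begin{proof}
The map is onto, so it suffices to show that every class in $H^1(M;\R)$ is pulled back from $K$. For $\phi\in H^1(X;\R)$ put
\[ x(\phi)=(\phi(\mu_\rho))_\rho,\qquad \omega(\phi)=\sum_\rho\phi(\mu_\rho)\phi(\lambda_\rho). \]
The image of $H^1(X;\R)$ in $H^1(\partial X;\R)$ is isotropic for the cup product. It follows that the quadratic form $\omega(\phi)$ depends only on $x(\phi)$. Hence $|\omega(\phi)|\leq n_0|x(\phi)|^2$ for a constant $n_0$.

If $\phi$ extends over $M$, then $\omega(\phi)=-n|x(\phi)|^2$. For $n>n_0$ this forces $x(\phi)=0$. Then $\phi$ vanishes on every block, so it is pulled back from $\Gamma$. It also vanishes on the meridians of the $V_\rho$, so it is pulled back from $K$.
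\end{proof}

Together with Poincar\'e duality, this gives the identification in Theorem \ref{dictionary}.

\begin{lem}\label{flux}
Let $\xi$ be an oriented plane bundle on $M$, with a nowhere zero section $\sigma$ over $\bigcup V_\rho$. Let $f_e$ be the Euler number of $\xi$ on $\Sigma_e$ relative to $\sigma$. Then $f$ is an integral cycle and $e(\xi)=h(f)$.
\end{lem}

\begin{proof}
The zero set of a generic extension of $\sigma$ is a 1-cycle in $X$ dual to $e(\xi)$. It has intersection number $f_e$ with $\Sigma_e$, so $\pi$ takes it to $f$.
\end{proof}

Give signs to the pants in $\partial B_v$, with equally many of each sign. Let $\gamma$ be the union of the annuli joining pants of opposite signs. Let $R_\pm$ be the union of the pants of sign $\pm$ and the annuli joining them to each other.

\begin{lem}\label{tautblock}
The sutured manifold $(B_v,\gamma)$ satisfies the hypotheses of Theorem \ref{sutured}.
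\end{lem}

\begin{proof}
The surfaces $R_\pm$ are incompressible, and $[R_+]\neq0$ since $R_-$ is non-empty. Suppose that an incompressible surface $S$ represents $[R_+]+[R_-]\in H_2(B_v,\gamma)$ and that $\chi_-(S)<|\chi(\partial B_v)|$. By Lemma \ref{block}, each component of $S$ is parallel to a subsurface of $\partial B_v$ with boundary in $\gamma$. The kernel of $H_2(\partial B_v,\gamma)\to H_2(B_v,\gamma)$ is generated by $[\partial B_v]=[R_+]-[R_-]$. So for some integer $k$ these subsurfaces add up to $(1+k)[R_+]+(1-k)[R_-]$. Since $\chi(R_+)=\chi(R_-)$, we obtain the contradiction
\[ \chi_-(S)\geq(|1+k|+|1-k|)\,|\chi(R_+)|\geq|\chi(\partial B_v)|.\qedhere \]
\end{proof}

\section{Euler classes on the constructed manifolds}\label{s:euler}

\subsection{The obstruction}

\begin{prop}\label{upper}
Part (2) of Theorem \ref{dictionary} holds.
\end{prop}

\begin{proof}
By approximation it suffices to treat a tight contact structure $\xi$. Its sign plays no role in the argument. Frame the core of $V_\rho$ by $\mu_\rho$. Consider the Legendrian links smoothly isotopic to the link of cores whose twisting numbers $-t_\rho$ are all non-positive. Choose one that minimizes $\sum t_\rho$.

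After an isotopy, $V_\rho=D^2\times S^1$ is a standard neighborhood of the corresponding component, with the product framing given by $\mu_\rho$. If $t_\rho>0$, we use the model $\ker(\cos(t_\rho\theta)\,dx-\sin(t_\rho\theta)\,dy)$ and put $\sigma=\partial_\theta$. If $t_\rho=0$, we use $\ker(dx-y\,d\theta)$ and put $\sigma=\partial_\theta+y\partial_x$. In the second case we choose the disk $D^2$ so that its boundary crosses $y=0$ many times. In both cases we can arrange that all the curves of $\partial\Sigma_e\cap T_\rho$ are closed orbits of $\sigma$. They are Legendrian with twisting number $-t_\rho$.

Make $\Sigma=\Sigma_e$ convex. No dividing arc cuts off a half-disk. Otherwise Theorem \ref{convex}(3) would replace one core by a curve of larger twisting, through an isotopy missing the other cores.

For a component $C$ of $\Sigma_\pm$, let $a(C)$ be the number of dividing arcs in its boundary. If $C$ is a disk then $a(C)\geq2$, by Theorem \ref{convex}(1) and the previous paragraph. Thus $\chi(C)-a(C)/2\leq0$ for every $C$. Let $a$ be the total number of dividing arcs. The two numbers $\chi(\Sigma_\pm)-a/2$ are then non-positive, and their sum is $\chi(\Sigma)=-1$. Their difference is the number $f_e$ of Lemma \ref{flux}. So $|f_e|\leq1$.

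Finally $f_e\equiv1+a\pmod2$, and $a$ is the sum of the $t_\rho$ over the three crossings of $e$. Hence $f\equiv\sum_\rho(1+t_\rho)\,\partial\rho\pmod2$.
\end{proof}

\subsection{Absorbing holonomy}
We do not control the holonomy of the foliations given by Theorem \ref{sutured}. The next lemma makes this harmless. Write $*$ for concatenation in $\operatorname{Homeo}^+(I)$. Fix a finite set $\mathcal H\subset\operatorname{Homeo}^+(I)$ that contains the identity and is closed under inversion. Call $u$ \emph{absorbing} if it fixes pointwise a Cantor set containing $0$ and $1$, whose gaps can be labelled by elements of $\mathcal H$ so that:
\begin{itemize}
\item on the closure of each gap, $u$ is conjugate to the label;
\item every label occurs between any two gaps.
\end{itemize}
All conjugacies preserve orientation.

\begin{lem}\label{absorb}
Any two absorbing homeomorphisms are conjugate. If $u,u'$ are absorbing and $g\in\mathcal H$, then $u^{-1}$ and $u*g*u'$ are absorbing. There are three absorbing homeomorphisms whose product is the identity.
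\end{lem}

\begin{proof}
A back-and-forth argument gives a bijection between the two sets of gaps that preserves order and labels. The conjugacies on the gaps then extend continuously to $I$. The second claim follows from the definition. For the third, label the gaps of one Cantor set by the permutations of the triples $(g,g^{-1},\mathrm{id})$, $g\in\mathcal H$, with every label occurring between any two gaps. Use the three entries to define the three homeomorphisms.
\end{proof}

\subsection{Constructing the foliations}

\begin{prop}\label{lower}
If $f$ is a mixed cycle, then $h(f)\in\E(M)$.
\end{prop}

\begin{proof}
Orient $\Gamma$ by $f$. Call a pair of pants in $\partial B_v$ positive if its edge leaves $v$, and negative otherwise. Since $f$ is a cycle, Lemma \ref{tautblock} applies, and we obtain a taut foliation of each block. Let $\mathcal H$ consist of the identity, a shift, the holonomies of all the sutures of the blocks, and their inverses. By Lemma \ref{absorb}, we can foliate each $\Sigma_e\times I$ transversely to $I$ so that all three boundary holonomies are absorbing. Together these give a co-oriented foliation of $X$.

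The foliation is tangent to $T_\rho$ along the annuli coming from the corners at which $\partial\rho$ changes direction with respect to $f$. Since $f$ is mixed, there are $2k\geq2$ of these annuli. Their co-orientations point alternately into and out of $X$, and $X$ has concave corners along their boundaries. The remaining $2k$ annuli are transverse to the foliation. Each has holonomy of the form $u_0*g_1*u_1*\dots*g_j*u_j$, with the $u_i$ absorbing and $g_i\in\mathcal H$. So this holonomy is absorbing.

Take a stack of saddles with $2k$ longitudinal sutures. To each tangential annulus attach a collar foliated by the suspension of an absorbing homeomorphism. Each suture of the resulting solid torus has holonomy $u*g*u'$ with $g$ a shift, and this is again absorbing. We can therefore glue the solid torus to $T_\rho$ so that the foliations match. After composing the gluing map with Dehn twists supported in a tangential annulus, its meridian is $\lambda_\rho+n\mu_\rho$. This gives a foliation $\mathcal F$ of $M$.

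To see that $\mathcal F$ is taut, suppose that it has a torus leaf $L$. The blocks, products and solid tori cut $L$ along curves that are essential in each of these pieces. So no part of $L$ is a disk, and hence none has negative Euler characteristic. Thus $L$ avoids the products $\Sigma_e\times I$ and the surfaces $R_\pm$. As the solid tori have no closed leaves, some block has a leaf that is a torus or an annulus. This leaf is incompressible, hence boundary parallel. It must then be an annulus parallel to a subannulus of a single suture. A transversal across that subannulus would meet the leaf twice from the same side, contradicting the co-orientation.

Finally, choose a boundary curve of one of the pants on $T_\rho$. It is a longitude of $V_\rho$, so its tangent field extends to a nowhere zero section $\sigma$ of $T\mathcal F$ over $V_\rho$. The leafwise direction parallel to $\mu_\rho$ defines a nowhere zero section on all of $T_\rho$. Hence $\sigma$ is homotopic to the tangent field along every other such boundary curve. Each $\Sigma_e$ lies in a leaf, so its relative Euler number is $f_e\chi(\Sigma_e)=-f_e$. By Lemma \ref{flux}, $e(\mathcal F)=-h(f)$. Now reverse the co-orientation.
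\end{proof}

\begin{proof}[Proof of Theorem \ref{dictionary}]
Only (3) remains. By (2) and Theorem \ref{vertices}, $B^*(M)\subset h(Q)$. For the converse we may assume that all valences are three. Every vertex of $\Gamma$ then has even degree, since its link is trivalent. Let $f$ be a vertex of $Q$. The edges with $|f_e|<1$ form a forest. At a leaf of this forest, the cycle condition would make $f_e$ an odd integer. So the forest is empty, and $h(f)\in\E(M)\subset B^*(M)$ by (1).
\end{proof}

The two bounds in Theorem \ref{dictionary} agree when all attaching paths are doubled.

\begin{cor}\label{network}
Let $\Gamma$ be a finite connected graph with positive integer capacities $w_e$, and let $h\colon H_1(\Gamma;\Z)\to\Z^b$ be onto. Suppose that $\ker h$ is generated by closed paths that together cross each edge $e$ at most $w_e$ times. Let $Q_w$ be the set of real cycles $z$ with $|z_e|\leq w_e$ for all $e$. Then there are infinitely many closed hyperbolic 3-manifolds $M$ with $b_1(M)=b$,
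\[ B^*(M)=2h(Q_w)\qquad\text{and}\qquad\E(M)=\{2h(z):z\in Q_w\text{ integral}\}. \]
\end{cor}

\begin{proof}
Attach a 2-cell along the square of each path. Add cells along $ee^{-1}$ until $d_e=2w_e+2$. Then $H_1(K;\Z)$ modulo torsion is $\Z^b$, and $Q=2Q_w$. An integral cycle vanishes in $H_1(K;\Z/2)$ exactly when all its coefficients are even. Apply Theorem \ref{dictionary}.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

Write $P=\{a:|\psi_i(a)|\leq\beta_i,\ 1\leq i\leq r\}$, where the $\psi_i$ are primitive integral functionals, one for each pair of opposite facets. We call $i$ a \emph{color}. In this section, ``bounded'' means bounded in terms of $P$ alone. The standard basis of $\Z^b$ is $\epsilon_1,\dots,\epsilon_b$.

\medskip
\textbf{Step 1}: \textit{A graph that carries $P$.}
The hyperplanes $\{\psi_i\in\Z\}$ cut $\R^b$ into compact rational polytopes. Let $\Gamma_0$ be the dual graph modulo $\Z^b$, and let $h_0\colon H_1(\Gamma_0;\Z)\to\Z^b$ be the natural surjection. An edge $\sigma$ has color $i$ if it is dual to a wall in $\{\psi_i\in\Z\}$, and we orient it towards increasing $\psi_i$. Then $\psi_i(h_0(z))$ is the sum of the coefficients of $z$ on the edges of color $i$.

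Let $m_\sigma\in\Q_{>0}$ be the proportion of the subtorus $\{\psi_i\in\Z\}/\Z^b$ occupied by the wall dual to $\sigma$. For $a\in\R^b$, the flux of the constant vector field $a$ through that wall is
\[ z^a_\sigma=m_\sigma\psi_i(a). \]
By the divergence theorem $z^a$ is a cycle, and $h_0(z^a)=a$. Dilating $P$ only changes the constants in the theorem. So we may assume that $v$ and $z^v$ are integral for every vertex $v$ of $P$. In particular each $m_\sigma\beta_i$ is a positive integer.

For $u\in\Z^b$, a generic segment from a point $x$ to $x+u$ defines an integral cycle $y^u$ with $h_0(y^u)=u$. Its coefficients on the edges of color $i$ lie between $0$ and $\psi_i(u)$.

\medskip
\textbf{Step 2}: \textit{Adjoining $N$-th roots.}
We add short cycles that generate $\Z^b$ modulo $N$, in such a way that every facet blocks all of them.

Fix an integer $L>\max_{i,k}|\psi_i(\epsilon_k)|$. For each $1\leq k\leq b$ and each $j\geq0$ with $2^j\leq N$, take an oriented circle $C_{k,j}$ made of $L$ edges of each color. Arrange these circles in a row in lexicographic order. Each shares one vertex with the next, and no vertex lies on three circles. Attach an arbitrarily colored path at the end of the row, to obtain a graph $\Theta$ with $J$ vertices, all of degree at most four. Any $J\geq brL\log_2(2N)$ is possible. Define $\theta\colon H_1(\Theta;\Z)\to\Z^b$ by $\theta(C_{k,j})=2^j\epsilon_k$.

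Replace every edge of $\Theta$ by two opposite arcs. Add loops until each vertex has exactly five outgoing, and hence five incoming, arcs of each color. Let $\Gamma$ have vertex set $V(\Gamma_0)\times V(\Theta)$, with one edge $(\sigma,\alpha)$ for each edge $\sigma$ of $\Gamma_0$ and each arc $\alpha$ of the same color. Every vertex of $\Theta$ has a loop of each color, so there is a copy of $\Gamma_0$ over it. We fix one such copy and call it a \emph{sheet}. In particular $\Gamma$ is connected. There are projections $p_0\colon\Gamma\to\Gamma_0$ and $p_1\colon\Gamma\to\Theta$, where $p_1$ collapses the edges coming from loops. The pair $(h_0p_0,p_1)$ maps $H_1(\Gamma;\Z)$ onto $\Z^b\oplus H_1(\Theta;\Z)$. So
\[ h=Nh_0p_0+\theta p_1\colon H_1(\Gamma;\Z)\to\Z^b \]
is onto. Let $s$ be a large integer, to be chosen in terms of $P$. Give an edge $e=(\sigma,\alpha)$ of color $i$ the capacity $w_e=sm_\sigma\beta_i\geq s$. Put $q_0=5s$ and $q=5sJ$.

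\medskip
\textbf{Step 3}: \textit{The hypothesis of Corollary \ref{network}.}
For each closed edge of $\Theta$, choose closed paths in its preimage that generate the kernel of $h_0p_0$ on that preimage. These preimages have bounded size, so the total length of the paths over each edge can be taken to be bounded.

These paths generate the kernel of $(h_0p_0,p_1)$. Indeed, a cycle with $p_1z=0$ is a sum of cycles that each lie over one closed edge. Modulo the chosen paths, such a cycle can be moved into either of the two sheets over that edge. So $z$ can be moved into a single sheet, where the claim is clear.

Lift each $C_{k,j}$ to a closed path $\tilde C_{k,j}$ of bounded length with $h_0p_0(\tilde C_{k,j})=0$. Let $N=\sum\nu_j2^j$ be the binary expansion. To generate $\ker h$ it remains to add the cycles
\[ 2\tilde C_{k,j}-\tilde C_{k,j+1}\qquad\text{and}\qquad\sum_j\nu_j\tilde C_{k,j}-y^{\epsilon_k}, \]
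where $y^{\epsilon_k}$ lies in a sheet. Those of the first kind are represented by paths of bounded length over two adjacent circles. The $b$ cycles of the second kind are represented by paths that run along the row and back. Altogether each edge is crossed a bounded number of times. So Corollary \ref{network} applies when $s$ is large.

\medskip
\textbf{Step 4}: \textit{The dual unit ball and the missing classes.}
For a cycle $z$ in $\Gamma$, the cycle $p_1z$ is constant along each circle of $\Theta$. We can compute this constant by averaging over the $L$ edges of color $i$. This gives
\begin{equation}\label{cut}
\psi_i(h(z))=\sum_{e\text{ of color }i}\kappa_ez_e.
\end{equation}
Here $\kappa_e=N\pm2^j\psi_i(\epsilon_k)/L$ if $p_1(e)$ is an edge of $C_{k,j}$, with the sign given by its direction, and $\kappa_e=N$ otherwise. By the choice of $L$, every $\kappa_e$ is positive. There are $5J$ arcs of color $i$, so $\sum\kappa_ew_e=Nq\beta_i$. Hence $h(Q_w)\subset NqP$.

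Define $\tilde z^a_{(\sigma,\alpha)}=z^a_\sigma$. This is a cycle with $p_1\tilde z^a=0$ and $h(\tilde z^a)=5JNa$. If $a\in P$ then $s\tilde z^a\in Q_w$. Therefore $h(Q_w)=NqP$.

Now let $z\in Q_w$ be integral with $h(z)\in\partial(NqP)$. After a change of sign, $\psi_i(h(z))=Nq\beta_i$ for some $i$. By (\ref{cut}), $z_e=w_e$ on every edge of color $i$. Opposite arcs have equal capacities, so $p_1z$ vanishes on the edges of $\Theta$ of color $i$. Every circle contains such an edge. Thus $p_1z=0$, and $h(z)\in N\Z^b$.

\medskip
\textbf{Step 5}: \textit{The realized classes.}
Let $a\in qP\cap\Z^b$. We find an integral $z\in Q_w$ with $h(z)=Na$. Write $a=5J\sum_v\lambda_vv$, summing over the vertices of $P$, with $\lambda_v\geq0$ and $\sum\lambda_v=s$. Let $v_0$ have the largest coefficient. Put $k_v=\lfloor\lambda_v\rfloor$ for $v\neq v_0$, and $k_{v_0}=s-\sum_{v\neq v_0}k_v\geq\lambda_{v_0}$. Then
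\[ u=a-5J\sum_vk_vv=\sum_{v\neq v_0}\eta_v(v-v_0),\qquad0\leq\eta_v<5J. \]
Split $u=u_1+\dots+u_J$ by distributing the integer parts of the $\eta_v$ evenly and putting all the fractional parts into $u_1$. Each $u_j$ is integral, bounded, and a non-negative combination of the vectors $v-v_0$. Place $y^{u_j}$ in the $j$-th sheet, and set
\[ z=\sum_vk_v\tilde z^v+\sum_jy^{u_j}. \]
This is an integral cycle with $h(z)=Na$.

Let $e=(\sigma,\alpha)$ have color $i$. The first sum contributes at most $w_e$ to $z_e$. If $\psi_i(v_0)=\beta_i$, then every $\psi_i(u_j)\leq0$, so the second sum contributes at most $0$. Otherwise the first sum contributes at most $w_e-m_\sigma k_{v_0}$, and the second a bounded amount. Since $k_{v_0}$ is at least $s$ divided by the number of vertices of $P$, we get $z_e\leq w_e$ once $s$ is large. In the same way $z_e\geq-w_e$.

Corollary \ref{network} and Steps 4 and 5 give $B^*(M)=2NqP$ and $\E_1(M)=\partial B^*(M)\cap2N\Z^b$. \qed

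\section{Prescribing the set of Euler classes}\label{s:prescribe}

\subsection{Proof of Theorem \ref{face}}
Write $A=\{2a_1,\dots,2a_m\}$. Let $\Gamma$ have two vertices $x$ and $y$. Take edges $e_1,\dots,e_m$ from $x$ to $y$, labelled $-a_1,\dots,-a_m$. Take $b$ edges from $y$ to $x$, labelled $\epsilon_b$ and $\epsilon_b+\epsilon_k$ for $k<b$. The labels define a surjection $h\colon H_1(\Gamma;\Z)\to\Z^b$. Give each $e_i$ capacity $w$, and give the other $b$ edges nearly equal capacities with sum $mw-1$. For large $w$, Corollary \ref{network} applies.

The last coordinate of $h(z)$ is maximal on $Q_w$ exactly when the $b$ edges from $y$ to $x$ are at full capacity. The remaining conditions then say that the numbers $w-z_{e_i}$ are non-negative and sum to $1$. So these cycles form a simplex whose only integral points are its vertices. The map $2h$ takes these vertices to a translate of $A$. \qed

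\subsection{Proof of Theorem \ref{only}}
Let $\Gamma$ have an edge $e_0$ from $x$ to $y$, edges $e_1,e_2,e_3$ from $y$ to $x$, and loops $l_1,\dots,l_{b-2}$ at $x$. Attach one 2-cell along a directed closed path representing
\[ r=3e_0+e_1+e_2+e_3+3(l_1+\dots+l_{b-2}), \]
and one along $e_je_j^{-1}$ for each $j=1,2,3$. All valences are three, and $H_1(K;\Z)=H_1(\Gamma;\Z)/\Z r\cong\Z^b$. By Theorem \ref{dictionary}(2), a non-zero Euler class is $h(f)$ for a cycle $f$ with values $\pm1$.

Since $f_{e_0}=f_{e_1}+f_{e_2}+f_{e_3}$, the cycle $f$ takes both signs. So there are $\kappa_e>0$ with $\sum\kappa_ef_er_e=0$. The functional $z\mapsto\sum\kappa_ef_ez_e$ descends to $H_1(K;\R)$, and its maximum on $Q$ is attained only at $f$. Hence $h(f)$ is a vertex of $B^*(M)$.

The even class $h(2l_1)$ is the image of $2l_1-r/3\in Q$. This cycle maximizes the functional $z_{l_1}-z_{e_0}$, which also descends. So the class has norm one. Its integral preimages are the cycles $2l_1+tr$ with $t\in\Z$, and none lies in $Q$. Hence it is not realized. \qed

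\subsection{Proof of Theorem \ref{rank2}}
Statement (1) implies (2) by Theorem \ref{vertices}. Assume (2), and scale so that $E\subset2\Z^2$. List the points of $E$ in cyclic order as $v_0,\dots,v_{2k-1}$, where $v_0$ is a vertex of $P=\operatorname{conv}E$. Then $v_k=-v_0$. For $1\leq i\leq k$ write
\[ d_i=\tfrac12(v_i-v_{i-1})=m_ia_i, \]
with $a_i$ primitive and $m_i\geq1$. Parallel vectors $d_i$ have consecutive indices and equal $a_i$, and $a_1,a_k$ are independent. Moreover
\begin{equation}\label{zono}
P=\sum_i[-d_i,d_i],\qquad v_l=\sum_{i\leq l}d_i-\sum_{i>l}d_i\quad(0\leq l\leq k).
\end{equation}
We build a complex with all valences three, containing one long circle for each $d_i$.

\medskip
\textbf{Step 1}: \textit{A torus with long geodesics.}
Fix an odd prime $\ell\geq\sum m_i$ not dividing $\det(a_1,a_k)$. In $\R^2/\ell\Z^2$ there are $\ell$ closed geodesics of direction $a_i$ through integer points. Assign $m_i$ of them to the index $i$, using distinct geodesics for distinct indices. Their preimage in $\R^2$ is a fixed periodic arrangement of lines.

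Let $p=\alpha^2+\beta^2$ be a large prime. Constants below are independent of $p$, and \emph{few} means at most a fixed power of $\log p$. Put
\[ \Lambda=\ell\,\langle(\alpha,\beta),(-\beta,\alpha)\rangle,\qquad T=\R^2/\Lambda,\qquad G=\Z^2/\Lambda\subset T,\qquad n=\ell p. \]
Then $T$ is a square torus of side $\ell\sqrt p$, and $G\cong(\Z/\ell)^2\times\Z/p$ has odd order. For large $p$, each $a_i$ has order $n$ in $G$, and $a_1,a_k$ generate $G$. So each assigned geodesic of direction $a_i$ lifts to a single geodesic in $T$, of class $na_i$. Let $\Gamma_0\subset T$ be the union of these lifts.

Let $\Omega$ be the family of elements $g$, $g+2^j\epsilon_1$ and $g+2^j\epsilon_2$ of $G$, for $1\leq 2^j\leq n$. We choose $g$ so that all of them are at distance at least $p^{1/4}$ from $0$. This excludes only $O(\sqrt p\log p)$ values of $g$. By binary expansion, every element of $G$ is the image of a vector in $\Z^\Omega$ of $\ell^1$-norm $O(\log p)$. The kernel of $\Z^\Omega\to G$ contains a basis $\mathcal B$ of $\Q^\Omega$ made of such vectors. To obtain it, take the doubling relations among the $2^j\epsilon_1$ and among the $2^j\epsilon_2$, together with the binary expansions of $n\epsilon_1$, $n\epsilon_2$ and $g$.

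\medskip
\textbf{Step 2}: \textit{The graph.}
A \emph{station} is a point $x\in G$ on a specified geodesic of $\Gamma_0$. At a station we detach that geodesic from the rest of $\Gamma_0$ and cut it. This leaves an incoming and an outgoing loose edge, which join $x$ to the neighboring vertices $x^-$ and $x^+$ of $\Gamma_0$. We call these vertices \emph{ports}. We reconnect the loose edges to form trees of three kinds, called \emph{connectors}.

\begin{itemize}
\item \emph{Joints.} For each $i$, take one station on each of its $m_i$ geodesics. Join the incoming edge at each station to the outgoing edge at the next, cyclically. The geodesics assigned to $i$ become one oriented circle $c_i$.
\item \emph{Necks.} Whenever $a_i=a_{i+1}$, choose $j$ with $a_j\neq a_i$, and take one station on each of $c_i$, $c_{i+1}$ and $c_j$. Reconnect all three circles through one new \emph{central edge}. The circle with the middle index crosses it in the direction opposite to the other two.
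\item \emph{Bridges.} For each $\omega\in\Omega$, form a cyclically ordered family of $\lceil\log^3p\rceil$ bridges. A bridge uses stations $x$ on $c_1$ and $y$ on $c_k$ with $x-y=\omega$, and joins the four loose edges at one vertex.
\end{itemize}
There are few stations, and we can choose them successively at mutual distances at least $p^{1/4}$. Indeed each station, or pair of stations for a bridge, has at least $p$ possible positions, and each earlier station excludes $O(\sqrt p)$ of them.

Call the resulting graph $\Gamma$. Each $c_i$ is an embedded circle in $\Gamma$. Each edge other than a central edge lies on exactly one $c_i$, and it has a displacement vector that is a positive multiple of $a_i$. Give the central edges displacement zero. Total displacement defines $h\colon H_1(\Gamma;\Z)\to\Z^2$, with $h(c_i)=nd_i$. This map is onto, because $\Omega$ generates $G$.

\medskip
\textbf{Step 3}: \textit{The relations.}
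Let $\Gamma_1\subset T$ be $\Gamma_0$ without the loose edges. Its faces are disks. Attaching them to $\Gamma$ gives a complex $K_0$, the union of $T$ and the connectors, in which the edges of $\Gamma_1$ have valence two. The map $h$ descends to $H_1(K_0;\Z)$, and on $H_1(T;\Z)$ it is the inclusion of $\Lambda$.

A \emph{pass} is a path through a connector from one port to another. Its \emph{offset} is the station where it enters minus the station where it leaves, an element of $G$. A list of few passes with total offset zero can be joined, by arcs in $T$, into a closed curve in $\ker h$. These arcs can be taken to have length $\sqrt p\,(\log p)^{O(1)}$. A \emph{double pass} through a bridge means two copies of $x^+y^+$ or two copies of $y^+x^+$. We use the following lists.
\begin{enumerate}[(a)]
\item For each bridge, the single pass $x^-x^+$, and separately the single pass $y^-y^+$.
\item For each two consecutive bridges in a family, $x^-y^-$ in the first together with $y^-x^-$ in the second.
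\item For each vector in $\mathcal B$, double passes representing twice that vector.
\item For each joint, two copies of its pass. For each neck, order its six ports cyclically, with the three at each end consecutive, and take each of the six passes between consecutive ports as a separate list. Finally, take one \emph{long list} that crosses every edge of every joint and neck exactly once. Complete each of these lists to total offset zero by $O(\log p)$ double passes. This is possible since $|G|$ is odd.
\end{enumerate}
Only $O(\log^2p)$ double passes are needed, so we can take them in distinct bridges. For each bridge not used in this way, add the list $x^+y^+,\ y^+x^+$.

Every edge of every connector is now crossed exactly three times. The lists also span $H_1(K_0,T;\Q)$. Indeed (a) and (b) reduce the contribution of the bridges to $\Q^\Omega$, which is killed by (c), and (d) kills the joints and necks.

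\medskip
\textbf{Step 4}: \textit{Making the arcs edge-disjoint.}
At each port choose three \emph{stubs}, which are straight paths in $\Gamma_1$ of length about $p^{1/5}$. One runs along the geodesic of the station, away from it. The other two run in opposite directions along a line crossing it at the port. No two stubs share an edge. Assign the three passes ending at the port to the three stubs.

We draw the arcs one at a time, each in its prescribed homotopy class. Lift the two stubs of an arc to the plane, as dictated by that class. Leave the first stub along a line of the arrangement that crosses it, and reach the second along a line that crosses it. If these two lines are parallel, connect them by a third. All this takes place in a disk of radius $\sqrt p\,(\log p)^{O(1)}$. Each line can be chosen among at least a constant times $p^{1/5}$ parallel lines. The disk meets only few lifts of stubs, loose edges and previously chosen segments, so we can choose each line to overlap none of them. A segment in the disk is much shorter than the geodesics of $\Gamma_0$, so it embeds in $T$. Thus the arcs together cross each edge of $\Gamma_1$ at most once.

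Attach a 2-cell along the curve of each list. In the same way, draw two further closed curves in $\Gamma_1$ that form a basis of $H_1(T;\Z)$ and share no edge with the arcs. We attach no cells along these two.

\medskip
\textbf{Step 5}: \textit{Completing the complex.}
Let $Z\subset\Gamma_1$ be the union of the edges that still have valence two. Modulo $2$, it is the sum of all the $c_i$ and the curves of all the lists. Hence $Z$ is a cycle modulo $2$, and $h(Z)\equiv n\sum d_i=-nv_0\equiv0$ modulo $2\Z^2$. Since $\Lambda$ has odd index, $Z$ vanishes in $H_1(T;\Z/2)$. So it bounds a union of faces, and we give it the boundary orientation.

One component of $Z$ contains the two extra curves of Step 4. Every other component is disjoint from both of them, and so is null-homologous in $T$. As $Z$ is null-homologous, the first component is null-homologous too. Attach a 2-cell along a directed Euler circuit of each component.

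In the resulting complex $K$ all valences are three. All the cells are attached along curves in $\ker h$, and $H_1(T;\Q)$ surjects onto $H_1(K;\Q)$. Therefore $h$ identifies $H_1(K;\Z)$ modulo torsion with $\Z^2$. Note also that the cell of the long list is the only one that crosses any joint an odd number of times, and it crosses each joint once. So a cycle that vanishes in $H_1(K;\Z/2)$ has the same parity on all the joints.

\medskip
\textbf{Step 6}: \textit{The Euler classes.}
Let $M$ be given by Theorem \ref{dictionary}. For $f\in Q$ and a linear functional $\phi$ on $\R^2$,
\begin{equation}\label{support}
\phi(h(f))\leq n\sum_i|\phi(d_i)|.
\end{equation}
So $h(Q)\subset nP$ by (\ref{zono}). Let $\delta_1\geq\dots\geq\delta_k$ be signs. The coefficient of $\sum\delta_ic_i$ on a central edge is an alternating sum of three of these signs, taken in order. It therefore equals $\pm1$, as do all the other coefficients. By Theorem \ref{dictionary} and (\ref{zono}), $nE\subset\E(M)$ and $B^*(M)=nP$.

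Conversely, let $h(f)\in\E_1(M)$, with $f$ as in Theorem \ref{dictionary}(2). After a change of sign, $h(f)$ lies on the side from $nv_{i_0-1}$ to $nv_{i_1}$, where $I=\{i_0,\dots,i_1\}$ indexes a maximal family of parallel $d_i$. Equality holds in (\ref{support}) for the functional defining this side. So, away from the central edges, $f$ equals $\delta_i=1$ along $c_i$ for $i<i_0$, and $\delta_i=-1$ along $c_i$ for $i>i_1$.

The cycle $f-\sum_{i\notin I}\delta_ic_i$ is then supported on $\bigcup_{i\in I}c_i$. These circles are disjoint, except that consecutive ones share a central edge. So they form a basis for the first homology of their union, and
\[ f=\sum_{i=1}^k\delta_ic_i\qquad\text{with}\quad\delta_i\in\{0,\pm1\}. \]
Every $c_i$ contains a joint, and some index lies outside $I$. By Step 5, all the $\delta_i$ are odd.

Suppose that $(\delta_i,\delta_{i+1})=(-1,1)$ with $i,i+1\in I$, and let $c_j$ be the third circle of the corresponding neck. Whether $j<i_0$ or $j>i_1$, the three signs alternate. So $f$ has coefficient $\pm3$ on the central edge, which is impossible. Thus $\delta_1\geq\dots\geq\delta_k$, and $h(f)\in nE$ by (\ref{zono}). Hence $\E_1(M)=nE$, where $n=\ell p$ is arbitrarily large. \qed

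\section{Further questions}

\textbf{Higher Betti numbers}: The Main Theorem prescribes the whole ball but produces only periodic sets of classes. Theorem \ref{face} produces arbitrary sets, but only on one face. We have not been able to do both at once for $b\geq3$.

\begin{question}
Does Theorem \ref{rank2} hold for every first Betti number? For example, can $B^*(M)$ be a large dilate of the standard cross-polytope in $\R^4$, with only its vertices in $\E_1(M)$?
\end{question}

\textbf{Classes of norm less than one}: Corollary \ref{network} determines all of $\E(M)$, but Theorem \ref{dictionary}(2) never excludes the class $0$. In particular we do not know whether $0$ is realized on the manifolds of Theorem \ref{only}.

\begin{question}
Which finite symmetric subsets of $\Q^b$ occur, up to scale, as $\E(M)$ for a closed hyperbolic 3-manifold $M$?
\end{question}

\end{document}
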